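\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\PD}{PD}

\title[Invariant sets from low-action curves]{A short proof that low-action
holomorphic curves detect invariant sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cristofaro-Gardiner and Prasad proved that holomorphic curves in a
symplectization, with bounded topology and with action tending to zero,
accumulate on cylinders over closed invariant sets. We give a short,
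self-contained proof, based on Stokes' theorem and the Cauchy--Schwarz
inequality. The proof needs no bound on the topology.

We then deduce their crossing energy theorem, with a constant independent of
the topology, and their Le Calvez--Yoccoz theorems, for all Reeb flows on closed
three-manifolds and all rational area-preserving diffeomorphisms of closed
surfaces.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main results}

Holomorphic curves of finite Hofer energy find periodic orbits. Fish--Hofer
\cite{FH} discovered that curves with no such energy bound still find closed
invariant sets. Building on their work, Cristofaro-Gardiner--Prasad \cite{CGP}
proved a compactness theorem for sequences of curves with small action, and used
it to show that invariant sets are plentiful in low-dimensional symplectic
dynamics.

The purpose of this article is to give an elementary proof of that compactness
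theorem. The proof is contained in \S\ref{sec:main}, and quotes no result about
compactness or area of holomorphic curves. It also removes a hypothesis, and
this shortens the path to the dynamical applications. We state these first.

\subsubsection{The Le Calvez--Yoccoz property}

An invariant set, not necessarily closed, is \emph{minimal} if each of its
orbits is dense in it. Le Calvez--Yoccoz \cite{LCY} proved that a homeomorphism
of $S^2$ cannot be minimal on the complement of a finite invariant set.

Let $\phi$ be a diffeomorphism of a closed surface $\Sigma$ preserving an area
form. That form induces a closed $2$-form $\omega_\phi$ on the mapping torus
$Y_\phi$. One calls $\phi$ \emph{rational} if $[\omega_\phi]$ is a real multiple
of a rational class.

\begin{thm}\label{thm:lcy}
Consider either a Reeb flow on a closed, connected three-manifold, or a rational
area-preserving diffeomorphism of a closed, connected, oriented surface. Then no
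proper compact invariant set has minimal complement. Moreover, there are
infinitely many proper compact invariant sets, and their union is dense.
\end{thm}

This contains \cite[Theorems 1 and 2]{CGP}. Those results assume in addition
that the diffeomorphism is monotone, or that the contact structure has torsion
first Chern class.

\subsubsection{Invariant sets from curves of arbitrary topology}
\label{sec:setup}

Our setting is that of \cite{CGP}. Let $Y$ be a closed, oriented manifold of
dimension $2n+1 \geq 3$. A \emph{framed Hamiltonian structure}
$\eta = (\lambda, \omega)$ consists of a $1$-form and a closed $2$-form with
$\lambda \wedge \omega^n > 0$. It determines a vector field $R_\eta$ by
$\lambda(R_\eta) = 1$ and $\omega(R_\eta, \cdot) = 0$. Write $a$ for the
$\bR$-coordinate on $\bR \times Y$, and put $\xi := \ker\lambda \subset TY$. An
almost-complex structure $J$ on $\bR \times Y$ is \emph{$\eta$-adapted} if it is
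translation-invariant, satisfies $J\partial_a = R_\eta$, and restricts to an
$\omega$-compatible complex structure on $\xi$. The pairs $(\eta, J)$ form a
space $\cD(Y)$, which carries the $C^\infty$ topology.

By a \emph{$J$-holomorphic curve} in an open set
$\Omega \subseteq \bR \times Y$ we mean a proper $J$-holomorphic map
$u: C \to \Omega$, where $C$ is a non-empty Riemann surface without boundary and
$u$ is non-constant on each component. If $\Omega$ is not mentioned, it is
$\bR \times Y$. The form $u^*\omega$ is non-negative, and the \emph{action} of
$u$ is
\[
\cA(u) := \int_C u^*\omega \in [0, \infty].
\]

Put $X := (-1,1) \times Y$. Closed sets $K_k \subseteq X$ \emph{converge} to a
closed set $K \subseteq X$ if every neighborhood of a point of $K$ meets $K_k$
for all large $k$, and every point of $X \setminus K$ has a neighborhood missing
$K_k$ for all large $k$. This is Hausdorff convergence; it is classical that
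every sequence has a convergent subsequence. The \emph{limit set} $\cX$ of a
sequence of curves $u_k: C_k \to \bR \times Y$ consists of all subsequential
limits of the sets $\tau_k(u_k(C_k)) \cap X$, where the $\tau_k$ are arbitrary
translations in the $\bR$-direction.

Here is the main theorem.

\begin{thm}\label{thm:main}
Suppose that $(\eta_k, J_k) \to (\eta, J)$ in $\cD(Y)$. Let $u_k$ be
$J_k$-holomorphic curves whose actions, computed using $\eta_k$, tend to zero.
Then each element of their limit set has the form $(-1,1) \times \Lambda$, where
$\Lambda \subseteq Y$ is non-empty, closed, and invariant under the flow of
$R_\eta$.
\end{thm}

This is \cite[Theorem 4]{CGP}, without the assumptions that the domains $C_k$
are finitely punctured closed surfaces and that $\inf_k \chi(C_k) > -\infty$.
The possibility of dropping the Euler characteristic bound is raised in
\cite[\S1.3.3]{CGP}.

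\subsubsection{The idea of the proof}

The only earlier proof that we know is the original one. It bounds the area of
each small connected piece of a low-action curve in terms of the Euler
characteristic, and then applies Fish's target-local Gromov compactness theorem
\cite{Fish}. The area bound is the hard part. One perturbs the height function,
cuts the curve into ``tracts'' along short gradient lines by means of several
estimates from \cite{FH}, and counts the tracts that a piece can meet.

We do not try to make the curves converge. Suppose instead that they accumulate
at a point $p$, but avoid a ball $D$ lying downstream of $p$ along one of the
vector fields $V = \pm\partial_a, \pm R_\eta$. There is a compactly supported
function $f \geq 0$, positive at $p$, which does all of its decreasing along $V$
inside $D$: elsewhere, $Vf$ is at least a fixed positive multiple of $f$. Since
the curves avoid $D$, one integration by parts gives
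\[
\int_C f^2 \ \lesssim\ \int_C f \cdot Vf
\ \lesssim\ \Big(\int_C f^2\Big)^{1/2} \cA(u)^{1/2},
\]
where the integrals are taken with respect to area. The integral of $f^2$
appears on both sides, so it is $O(\cA(u))$, with no need for an a priori bound.
Thus the area near $p$ tends to zero, contradicting the monotonicity lemma.

\subsection{The crossing energy theorem}

A neighborhood $U$ of a compact invariant set $\Lambda$ is \emph{isolating} if
$\Lambda$ contains every compact invariant subset of $U$. When such a
neighborhood exists, $\Lambda$ is \emph{locally maximal}. Ginzburg--G\"urel
\cite{GG14, GG18} showed that a Floer cylinder needs a definite amount of energy
to escape from an isolating neighborhood. A version for symplectizations is
\cite[Theorem 5]{CGP}, where the constant depends on an Euler characteristic
bound. We remove this dependence. The \emph{level} of a curve $u$ at height $s$
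is the set $\{y \in Y \mid (s,y) \in u(C)\}$.

\begin{thm}\label{thm:crossing}
Fix $(\eta, J) \in \cD(Y)$, a compact $R_\eta$-invariant set $\Lambda$ with an
isolating neighborhood $U$, and a set $W$ with $\overline{W} \subseteq U$. There
exist $c > 0$ and a neighborhood $\cN$ of $(\eta, J)$ in $\cD(Y)$ with the
following property. If $(\eta', J') \in \cN$, and $u$ is a $J'$-holomorphic
curve with one level contained in $W$ and another not contained in $U$, then
$\cA(u) > c$.
\end{thm}

\subsection{Further results and remarks}

\subsubsection{Locally maximal sets}

As in \cite{CGP}, Theorem~\ref{thm:lcy} comes from a sharper statement, modeled
on results of Franks \cite{Franks} and Salazar \cite{Salazar} for the
two-sphere. It contains \cite[Theorems 6 and 7]{CGP}.

\begin{thm}\label{thm:locmax}
In either setting of Theorem~\ref{thm:lcy}, a proper compact invariant set that
contains every periodic orbit is not locally maximal.
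\end{thm}

\subsubsection{Related work}

Applying Stokes' theorem to long, nearly tangent submanifolds is a classical way
to build invariant \emph{measures}; see Sullivan \cite{Sullivan} and, for
holomorphic curves in the present setting, Prasad \cite{Prasad}. Such arguments
divide by the total mass, and so lose sight of the parts of a curve that carry a
small fraction of it. The closest relative of our estimate is Fish--Hofer's
exponential area bound \cite[Theorem 9]{FH}, which applies Stokes' theorem and
Gronwall's inequality in the $\bR$-direction to regions cut out of the domain.
We localize with a function on the target instead. Squaring a cutoff function
and absorbing the error is the familiar device from Caccioppoli's inequality.
The monotonicity lemma is due to Gromov \cite{Gromov}, and we include its
standard proof; compare \cite{Sikorav}.

The plan for the dynamical applications is that of \cite{CGP}, and the use of
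crossing energy to rule out local maximality goes back to \cite{GG14, GG18}. The
low-action curves in \S\ref{sec:curves} are not new; see
\cite{CGH, CGHP, EH, CGP}. What we gain there is that their topology no longer
has to be estimated. Those estimates are the source of the torsion and
monotonicity assumptions in \cite{CGP}. We neither use nor reprove them, and the
same goes for the connected-local area bound \cite[Proposition 5.1]{CGP}.

A very recent preprint of Cristofaro-Gardiner--Edtmair \cite{CGE} constructs a
Birkhoff section for every Reeb flow on a closed three-manifold. We have not
seen its full text, and cannot exclude some overlap with the three-dimensional
case of our results.

\subsection{Outline of article}

In \S\ref{sec:dynamics} we deduce Theorems~\ref{thm:lcy}, \ref{thm:crossing} and
\ref{thm:locmax} from the results of the later sections. In \S\ref{sec:curves}
we obtain low-action curves from known properties of embedded contact homology
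(ECH) and periodic Floer homology (PFH). In \S\ref{sec:main} we prove
Theorem~\ref{thm:main}. That section uses only the definitions in
\S\ref{sec:setup}, and can be read first.

\section{Proofs of the dynamical results}\label{sec:dynamics}

Besides Theorem~\ref{thm:main}, this section uses Proposition~\ref{prop:prop},
which is the local statement behind that theorem, and the following existence
result. Their proofs are deferred.

\subsection{Existence of low-action curves}

We regard a contact form $\lambda$ as the framed Hamiltonian structure
$(\lambda, d\lambda)$. The mapping torus
$Y_\phi = [0,1] \times \Sigma / (1,x) \sim (0, \phi(x))$ carries the structure
$(dt, \omega_\phi)$, where $t$ is the coordinate on $[0,1]$. Its vector field
generates the suspension flow of $\phi$.

\begin{prop}\label{prop:curves}
Let $(Y, \eta)$ be a closed, connected contact three-manifold, or the mapping
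torus of a diffeomorphism as in Theorem~\ref{thm:lcy}. Fix an $\eta$-adapted
$J$, a point $z \in Y$, and $\epsilon > 0$. Then there exist $L > 0$, sequences
$(\eta_k, J_k) \to (\eta, J)$ and $z_k \to z$, and $J_k$-holomorphic curves
$u_k: C_k \to \bR \times Y$, such that for each $k$:
\begin{enumerate}[(a)]
\item $(0, z_k) \in u_k(C_k)$;
\item $\cA(u_k) < \epsilon$;
\item any open set containing all closed orbits of $R_{\eta_k}$ of period at
most $L$ contains all sufficiently high levels of $u_k$.
\end{enumerate}
\end{prop}

\subsection{Proof of the crossing energy theorem}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
Choose a compact neighborhood $N$ of $\Lambda$ with $W \subseteq N \subseteq U$.
If the theorem fails, there are $(\eta_k, J_k) \to (\eta, J)$ and
$J_k$-holomorphic curves $u_k$ with $\cA(u_k) \to 0$, each having one level
contained in $N$ and another that is not. Move from the first height to the
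second in steps of size at most $1/2$, and stop when the level first fails to
lie in $N$. After translating $u_k$, we may therefore assume that its level at
height $0$ lies in $N$, and that it passes through a point $(s_k, y_k)$ with
$|s_k| \leq 1/2$ and $y_k \notin N$.

Pass to a subsequence along which both $(s_k, y_k)$ and $u_k(C_k) \cap X$
converge. By Theorem~\ref{thm:main}, the second limit is
$(-1,1) \times \Lambda'$ for a compact invariant set $\Lambda'$. This set
contains $\lim y_k$, which is not in $\Lambda$. Since $U$ is isolating, there
must be a point $y \in \Lambda' \setminus N$.

Put $\Omega := \bR \times (Y \setminus N)$. The image of $u_k$ misses
$\Omega \cap \{a = 0\}$, so the restriction of $u_k$ to
$u_k^{-1}(\Omega \cap \{a > 0\})$ is a proper map to $\Omega$. These
restrictions have action tending to zero. The distance from their images to
$(1/2, y)$ tends to zero, while they stay away from $(-1/2, y)$. This
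contradicts Proposition~\ref{prop:prop} with $V = -\partial_a$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:locmax} and \ref{thm:lcy}}

\begin{proof}[Proof of Theorem~\ref{thm:locmax}]
If $U_0 \subseteq \Sigma$ is an open isolating neighborhood of a compact
$\phi$-invariant set, then the complement of
$\{0\} \times (\Sigma \setminus U_0)$ in $Y_\phi$ isolates its suspension. It
therefore suffices to treat the flow of $R_\eta$, with $(Y, \eta)$ as in
Proposition~\ref{prop:curves}.

Suppose that $\Lambda \neq Y$ is locally maximal and contains every closed
orbit. Choose $z \notin \Lambda$, an isolating neighborhood $U$ with
$z \notin \overline{U}$, and an open set $W \supseteq \Lambda$ with
$\overline{W} \subseteq U$. Fix an $\eta$-adapted $J$, take $c$ and $\cN$ from
Theorem~\ref{thm:crossing}, and apply Proposition~\ref{prop:curves} with
$\epsilon = c$.

For large $k$, every closed orbit of $R_{\eta_k}$ of period at most $L$ lies in
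$W$. Otherwise, for infinitely many $k$, some point of $Y \setminus W$ would
return to itself under the flow of $R_{\eta_k}$ at a time in $[L, 2L]$, and a
limit of these points would be a periodic point of $R_\eta$ outside $W$. So, by
(c), the curve $u_k$ has a level contained in $W$ when $k$ is large. For large
$k$ we also have $(\eta_k, J_k) \in \cN$ and $z_k \notin U$. By (a) and
Theorem~\ref{thm:crossing}, $\cA(u_k) > c$. This contradicts (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lcy}]
We follow \cite[\S2.4]{CGP}. Let $\Lambda$ be a proper compact invariant set.
We first find an orbit $O$ in its complement that is not dense there. If some
periodic orbit lies outside $\Lambda$, take that orbit. Otherwise, let $N$ be a
compact neighborhood of $\Lambda$ other than the whole manifold. By
Theorem~\ref{thm:locmax}, $N$ is not isolating, so $N \setminus \Lambda$
contains an orbit $O$. This orbit misses the complement of $N$, which is open
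and non-empty.

In both cases $\Lambda \cup \overline{O}$ is a proper compact invariant set
strictly larger than $\Lambda$. Hence no proper compact invariant set is maximal
under inclusion. It follows that there are infinitely many of them, and that the
closure of their union is the whole manifold.
\end{proof}

\section{Low-action curves from ECH and PFH}\label{sec:curves}

Here we prove Proposition~\ref{prop:curves}. We use two known theorems about the
$U$-map, both of which are also inputs to \cite{CGP}. They play no role in the
proof of Theorem~\ref{thm:main}.

\subsection{Review of the \texorpdfstring{$U$}{U}-map}

General references are \cite{Hut02, Hut14, EH}. Let $(Y, \eta)$ be as in
Proposition~\ref{prop:curves}, and assume for now that all closed orbits are
nondegenerate. Fix $\Gamma \in H_1(Y; \bZ)$. In the mapping torus case, we
require that its \emph{degree} $d := \langle [dt], \Gamma \rangle$ be
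sufficiently large, in terms of the genus of $\Sigma$, and that
\begin{equation}\label{eq:monotone}
c_1(\xi) + 2\PD(\Gamma) = \kappa [\omega] \in H^2(Y; \bR)
\quad\text{for some } \kappa > 0.
\end{equation}

The ECH or PFH chain complex is a vector space over $\bZ/2$. Its generators are
certain finite collections of closed orbits, with positive integer
multiplicities, of total homology class $\Gamma$. Given a point $z$ on no closed
orbit and a generic adapted $J$, the complex has a differential and a chain map
$U_z$, which induces a map $U$ on homology.

If $\langle U_z \alpha, \alpha' \rangle \neq 0$, then there is a
\emph{$U$-current} from $\alpha$ to $\alpha'$. This is a finite sum of connected
$J$-holomorphic curves, with positive integer weights, that passes through
$(0,z)$, has ECH index $2$, and is asymptotic to $\alpha$ as $a \to +\infty$ and
to $\alpha'$ as $a \to -\infty$. Its action is the weighted sum of the actions
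of its components. In particular, if $U_z^m \alpha_0 \neq 0$ for a generator
$\alpha_0$, then there is a \emph{string of length $m$} starting at $\alpha_0$,
by which we mean generators $\alpha_0, \ldots, \alpha_m$ together with
$U$-currents $\cC_i$ from $\alpha_{i-1}$ to $\alpha_i$.

\subsubsection{The contact case}

Write $\ell(\alpha) := \int_\alpha \lambda$ for the total period of a generator.
For a nonzero ECH class $\sigma$, let $c_\sigma(\lambda)$ be the least $L$ such
that $\sigma$ is represented by a sum of generators with $\ell \leq L$. The
homology and the map $U$ depend only on the contact structure, and
$c_\sigma(h\lambda)$ extends $C^0$-continuously to all smooth functions $h > 0$,
whether or not $h\lambda$ is nondegenerate \cite[\S2]{CGH}. The ECH volume
formula \cite{CGHR} has the following consequence.

\begin{prop}[{\cite[Corollary 2.2]{CGH}}]\label{prop:ech}
For any contact form $\lambda$ on a closed, connected three-manifold, and a
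suitable $\Gamma$, there are nonzero ECH classes $\sigma_0, \sigma_1, \ldots$
with $U\sigma_{m+1} = \sigma_m$ and $c_{\sigma_m}(\lambda)/m \to 0$.
\end{prop}

\subsubsection{The mapping torus case}

Here every generator has total period $d$, so by nondegeneracy there are only
finitely many generators. The ECH index is additive, and a class
$Z \in H_2(Y; \bZ)$, viewed as a relative class from a generator to itself, has
index $\langle c_1(\xi) + 2\PD(\Gamma), Z \rangle$
\cite[Proposition 1.6]{Hut02}. The next result rests on the Lee--Taubes
isomorphism \cite{LT}.

\begin{prop}[{\cite[Theorem 1 and Remark 3]{CGPPZ}}]\label{prop:pfh}
If $\phi$ is nondegenerate, and $\Gamma$ satisfies \eqref{eq:monotone} and has
sufficiently large degree in terms of the genus of $\Sigma$, then there is a
nonzero PFH class $\sigma$ with $U^j\sigma = \sigma$ for some $j \geq 1$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:curves}}

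\begin{proof}
\textbf{Step 1:} We reduce to a statement about $U$-currents. Choose
nondegenerate structures $\eta_k \to \eta$. In the contact case these come from
contact forms $h_k\lambda$ with $h_k \to 1$. In the mapping torus case we take
$\eta_k = (dt, \omega_\phi + dH_k \wedge dt)$ with $H_k \to 0$; these are the
mapping tori of Hamiltonian perturbations of $\phi$, and have the same $\xi$ and
$[\omega]$ as $\eta$. Choose $z_k \to z$ lying on no closed orbit of
$R_{\eta_k}$, and generic $\eta_k$-adapted $J_k \to J$.

It suffices to find $L$ such that, for all large $k$, there is a $U$-current for
$(\eta_k, J_k, z_k)$ that has action less than $\epsilon$ and starts at a
generator of total period at most $L$. Indeed, its component through $(0, z_k)$
then satisfies (a)--(c).

\smallskip
\noindent\textbf{Step 2:} Consider the contact case. By
Proposition~\ref{prop:ech}, we can fix $m$ such that
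$L := c_{\sigma_m}(\lambda) + 1 < m\epsilon$. For large $k$, the class
$\sigma_m$ is represented by a sum of generators for $h_k\lambda$ with
$\ell \leq L$. Since $U^m\sigma_m \neq 0$, a string of length $m$ starts at one
of them. By Stokes' theorem,
$0 \leq \cA(\cC_i) = \ell(\alpha_{i-1}) - \ell(\alpha_i)$. Hence
$\ell(\alpha_i) \leq L$ for all $i$, and some $\cC_i$ has action at most
$L/m < \epsilon$.

\smallskip
\noindent\textbf{Step 3:} Consider the mapping torus case. As
$TY \cong \xi \oplus \bR$ is trivial, $c_1(\xi) = 2b$ for an integral class $b$.
By rationality, some integral class $b'$ is a positive multiple of
$[\omega_\phi]$ over $\bR$. Take $\PD(\Gamma) = rb' - b$ for a positive integer
$r$. Then \eqref{eq:monotone} holds, and $\kappa, d \to \infty$ as
$r \to \infty$. Fix $r$ so large that Proposition~\ref{prop:pfh} applies and
$2/\kappa < \epsilon$, and put $L := d$.

For each $k$, Proposition~\ref{prop:pfh} gives strings of every length. There
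are finitely many generators, so some string, of length $m \geq 1$ say, has
$\alpha_m = \alpha_0$. Its currents add up to a class $Z \in H_2(Y; \bZ)$, and
\[
2m = \langle c_1(\xi) + 2\PD(\Gamma), Z \rangle
   = \kappa \sum_{i=1}^m \cA(\cC_i).
\]
So some $\cC_i$ has action at most $2/\kappa < \epsilon$.
\end{proof}

\section{Invariant sets from low-action curves}\label{sec:main}

We now prove Theorem~\ref{thm:main}. Throughout, $Y$ has arbitrary odd dimension
at least $3$, and $(\eta_k, J_k) \to (\eta, J)$ is a convergent sequence in
$\cD(Y)$.

\subsection{Notation}

The pair $(\eta, J)$ determines a $J$-invariant metric
\[
g := da \otimes da + \lambda \otimes \lambda + \omega(\cdot, J\cdot)
\]
on $\bR \times Y$. The tangent bundle is the orthogonal sum of the $J$-invariant
subbundles $P := \operatorname{Span}(\partial_a, R_\eta)$ and $\xi$, and $P$ is
the kernel of $\omega$. For a $J$-holomorphic curve $u: C \to \Omega$, let $\mu$
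be the area measure of $u^*g$ on $C$. Functions on $\Omega$ are integrated over
$C$ by composing them with $u$. We write $g_k$ and $\mu_k$ for the corresponding
objects attached to $(\eta_k, J_k)$ and a curve $u_k$.

A sequence of curves $\{u_k\}$ \emph{approaches} a point $p$ if each
neighborhood of $p$ meets $u_k(C_k)$ for all large $k$. This property passes to
subsequences.

\subsection{Propagation along flow lines}

The theorem follows quickly from the next statement.

\begin{prop}\label{prop:prop}
Let $u_k: C_k \to \Omega$ be $J_k$-holomorphic curves in an open set
$\Omega \subseteq \bR \times Y$, with $\cA(u_k) \to 0$. Let $\psi^t$ be the flow
of $V \in \{\pm\partial_a, \pm R_\eta\}$. Suppose that $T > 0$ and that
$\psi^t(p) \in \Omega$ for all $t \in [0,T]$. If $\{u_k\}$ approaches $p$, then
it approaches $\psi^T(p)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K \in \cX$. After translating the curves and passing to a subsequence, we
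have $u_k(C_k) \cap X \to K$. Then $K$ is the set of points of $X$ approached by
$\{u_k\}$. Apply Proposition~\ref{prop:prop} with $\Omega = \bR \times Y$.
Taking $V = \pm\partial_a$ shows that $K = (-1,1) \times \Lambda$ for a closed
set $\Lambda$, and taking $V = \pm R_\eta$ shows that $\Lambda$ is invariant.

Suppose that $\Lambda$ is empty. Since $Y$ is compact, $u_k$ misses
$\{0\} \times Y$ for large $k$. Restrict each $u_k$ to one component of its
domain. Along a subsequence, these curves lie on the same side of
$\{0\} \times Y$, say in $\{a > 0\}$; the other case is symmetric. By
properness, $a \circ u_k$ attains its minimum. Translate $u_k$ so that this
minimum is $0$. A further subsequence then approaches some point $(0, y)$, but
does not approach $(-1, y)$. This contradicts Proposition~\ref{prop:prop}.
\end{proof}

\subsection{Two area bounds}

To prove Proposition~\ref{prop:prop}, we compare an upper bound for area with a
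lower bound. The upper bound is the main point. For
$V \in \{\pm\partial_a, \pm R_\eta\}$, define a $1$-form $\beta := g(JV, \cdot)$.
Explicitly, $\beta = \pm\lambda$ if $V = \pm\partial_a$, and $\beta = \mp da$ if
$V = \pm R_\eta$.

\begin{lem}[Weighted area bound]\label{lem:upper}
Let $u: C \to \Omega$ be a $J$-holomorphic curve of finite action, let $T > 0$,
and let $f$ be a smooth function with compact support in $\Omega$ such that
\begin{equation}\label{eq:growth}
0 \leq f \leq T \cdot Vf \quad\text{at every point of } u(C).
\end{equation}
Let $M$ be the maximum of the $2$-form
$\theta := 2\,df \wedge \beta + f\,d\beta$ on pairs of unit vectors. Then
\[
\int_C f^2\,d\mu \leq \tfrac{9}{4}\, T^2 M^2 \cA(u).
\]
\end{lem}

\begin{proof}
At a point where $du \neq 0$, choose a unit vector $v$ in the image of $du$, so
that $(v, Jv)$ is an oriented orthonormal basis of this image. Write
$v = v_P + v_\xi$ according to the splitting $P \oplus \xi$, and put
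$e := |v_\xi| \leq 1$. Then $\omega(v, Jv) = e^2$. So $e$ does not depend on the
choice of $v$, and
\[
\int_C e^2\,d\mu = \cA(u).
\]

The pair $(V, JV)$ is an orthonormal basis of $P$. One of its members is
$\pm\partial_a$, and $d\beta$ is pulled back from $Y$, so $d\beta(V, JV) = 0$.
Also $\beta(V) = 0$ and $\beta(JV) = 1$. Therefore $\theta(V, JV) = 2\,Vf$. From
the expansion
\[
\theta(v, Jv) = (1 - e^2)\,\theta(V, JV) + \theta(v_P, Jv_\xi)
  + \theta(v_\xi, Jv)
\]
we obtain
\begin{equation}\label{eq:pointwise}
|\theta(v, Jv) - 2\,Vf| \leq 3Me.
\end{equation}

Now $f\theta = d(f^2\beta)$, and $u^*(f^2\beta)$ has compact support because $u$
is proper. By Stokes' theorem, $\int_C f\,\theta(v, Jv)\,d\mu = 0$. Combining
this with \eqref{eq:growth}, \eqref{eq:pointwise} and the Cauchy--Schwarz
inequality gives
\[
\frac{2}{T}\int_C f^2\,d\mu
\leq \int_C 2f\,Vf\,d\mu
\leq 3M\int_C f e\,d\mu
\leq 3M\Big(\int_C f^2\,d\mu\Big)^{1/2}\cA(u)^{1/2}.
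\]
The integral of $f^2$ is finite, again by properness, and the lemma follows.
\end{proof}

The lower bound is the usual monotonicity lemma.

\begin{lem}[Monotonicity]\label{lem:lower}
Suppose that $J_k$-holomorphic curves $u_k: C_k \to \Omega$ approach
$p \in \Omega$. Then $\liminf_k \mu_k(u_k^{-1}(B)) > 0$ for every open
neighborhood $B \subseteq \Omega$ of $p$.
\end{lem}

\begin{proof}
Choose coordinates around $p$ in which $J(p)$ is the standard complex structure,
and let $\omega_0$ be the standard symplectic form. Fix a closed coordinate ball
in $B$, centered at $p$ and of radius $2r_0$. If $r_0$ is small and $k$ is
large, then on every $J_k$-complex tangent line over this ball, $\omega_0$ is at
least half the Euclidean area form. The metrics $g_k$ are uniformly equivalent
to the Euclidean metric on the ball, so it suffices to bound Euclidean area.

Pick $p_k \in u_k(C_k)$ with $p_k \to p$, and fix a large $k$. For
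$0 < r \leq r_0$, let $A(r) > 0$ be the area of the compact set
$\{|u_k - p_k| \leq r\} \subseteq C_k$. For almost every $r$, this set is a
surface with smooth boundary, and by the coarea formula the length of its
boundary is at most $A'(r)$. A primitive of $\omega_0$ has integral at most
$l^2/2$ over any loop of length $l$, as one sees by using the primitive
$\frac12\omega_0(x - x_0, \cdot)$ with $x_0$ on the loop. Stokes' theorem now
gives $A(r) \leq A'(r)^2$. Thus the non-decreasing function $\sqrt{A}$ has
derivative at least $1/2$ almost everywhere, and $A(r_0) \geq r_0^2/4$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:prop}}

\begin{proof}
Suppose that $\{u_k\}$ approaches $p$ but not $q := \psi^T(p)$. After passing to
a subsequence, all the curves miss a closed ball $D$ centered at $q$. Shrink $D$
so that $\psi^{-t}(D) \subset \Omega$ for all $t \in [0,T]$. Choose a smooth
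function $\rho \geq 0$, supported in $D$, with $\rho(q) > 0$.

Let $V_k \in \{\pm\partial_a, \pm R_{\eta_k}\}$ be the vector field
corresponding to $V$, let $\psi_k^t$ be its flow, and define
\[
f_k := \int_0^T (T - t)\,\rho \circ \psi_k^t\,dt \ \geq 0.
\]
Since $V_k \to V$ smoothly, $f_k$ is supported in a fixed compact subset of
$\Omega$ for large $k$, and converges in $C^1$ to the function $f$ defined in
the same way using $\psi^t$. Since $\rho(\psi^t(p)) > 0$ for $t$ near $T$, we
have $f(p) > 0$. Hence there are $\delta > 0$ and an open neighborhood
$B \subseteq \Omega$ of $p$ such that $f_k \geq \delta$ on $B$ for large $k$.

Integration by parts in $t$ gives
\[
V_k f_k = \int_0^T (T - t)\,\frac{d}{dt}\big(\rho \circ \psi_k^t\big)\,dt
        = -T\rho + \int_0^T \rho \circ \psi_k^t\,dt
        \ \geq\ -T\rho + \frac{f_k}{T}.
\]
The function $\rho$ vanishes on $u_k(C_k)$, so $0 \leq f_k \leq T \cdot V_k f_k$
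there. We may therefore apply Lemma~\ref{lem:upper} to $(\eta_k, J_k)$, $V_k$,
$u_k$ and $f_k$. The resulting constants $M_k$ are bounded, because $f_k \to f$
in $C^1$ and $(\eta_k, J_k) \to (\eta, J)$. We conclude that
\[
\delta^2\,\mu_k(u_k^{-1}(B)) \leq \int_{C_k} f_k^2\,d\mu_k
\leq \tfrac{9}{4}\,T^2 M_k^2\,\cA(u_k) \longrightarrow 0.
\]
This contradicts Lemma~\ref{lem:lower}.
\end{proof}

\end{document}
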